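\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vj}{\mathbf{j}}
\newcommand{\vJ}{\mathbf{J}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Rey}{\mathfrak{R}}
\newcommand{\tS}{\widetilde S}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\D}{\,\mathrm{d}}
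\newcommand{\intO}[1]{\int_\Omega #1 \D x}
\newcommand{\ly}{\langle y\rangle}

\title{Non--uniqueness of weak solutions to the\\ Navier--Stokes--Fourier system of a perfect gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unforced 3--D Navier--Stokes--Fourier system with the Boyle--Mariotte law, arbitrary specific heat, and constant viscosity and heat conductivity. Firstly, we show that its finite energy weak solutions are not unique. There are periodic initial data, arbitrarily close to equilibrium in energy, with uncountably many weak solutions on a prescribed time interval. These solutions have no vacuum, their velocity is continuous in time with values in $H^1$, they conserve the total energy, and they satisfy the balances of internal energy and of entropy as equalities. An additional entropy production with a given smooth profile can be prescribed as well. Secondly, we show that the system is not sequentially stable: a strong limit of weak solutions with bounded energy need not satisfy the momentum equation. The proof stores kinetic energy in small, dense and fast pellets of gas, which are protected from frictional heat by evaporation.
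\end{abstract}

\section{Introduction}

The Navier--Stokes--Fourier system governs a gas that is compressible, viscous and heat conducting. It is the dissipative counterpart of the Euler system of gas dynamics, and one may hope that dissipation removes the ill--posedness of the latter. We show that, for a perfect gas, it does not.

\subsection{Navier--Stokes--Fourier system}

Let $\Omega=\R^3/\mathbb Z^3$ and $0<T<\infty$. The unknowns are the density $\vr$, the temperature $\vt$ and the velocity $\vu$. With the pressure $\vr\vt$ and the specific internal energy $c_v\vt$, the equations in $(0,T)\times\Omega$ are
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{N1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla(\vr\vt)&=\Div\bS(\nabla\vu),\label{N2}\\
c_v\big(\partial_t(\vr\vt)+\Div(\vr\vt\vu)\big)-\kappa\Delta\vt&=D-\vr\vt\Div\vu,\label{N3}
\end{align}
where
\[
\bS(\nabla\vu)=\mu\Big(\nabla\vu+\nabla\vu^T-\frac23\Div\vu\,\I\Big)+\eta\Div\vu\,\I,\qquad D=\bS(\nabla\vu):\nabla\vu\ge0 .
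\]
The constants $c_v,\mu,\kappa>0$ and $\eta\ge0$ are arbitrary and remain fixed. The standard weak formulation, see Feireisl and Novotn\'y \cite{FN}, replaces \eqref{N3} by the entropy inequality
\begin{equation}\label{N4}
\partial_t(\vr s)+\Div(\vr s\vu)-\kappa\Delta\log\vt\ge\frac D\vt+\kappa|\nabla\log\vt|^2,\qquad s=c_v\log\vt-\log\vr,
\end{equation}
together with the conservation of total energy,
\begin{equation}\label{N5}
\intO{\Big(\frac12\vr|\vu|^2+c_v\vr\vt\Big)(t,\cdot)}=\intO{\Big(\frac12\vr_0|\vu_0|^2+c_v\vr_0\vt_0\Big)}.
\end{equation}

\begin{Definition}[\bf Weak solution]\label{Dweak}
A triple $(\vr,\vt,\vu)$ with $\vr,\vt>0$ a.e.\ is a \emph{weak solution} with initial data $(\vr_0,\vt_0,\vu_0)$ if
\[
\vr,\ \vr|\vu|^2,\ \vr\vt,\ \vr s\in L^\infty(0,T;L^1),\quad \vu,\ \log\vt\in L^2(0,T;H^1),\quad \vr s\vu,\ D/\vt\in L^1((0,T)\times\Omega),
\]
the relations \eqref{N1}, \eqref{N2}, \eqref{N4}, including their initial values, hold against test functions in $C_c^\infty([0,T)\times\Omega)$ (non--negative ones for \eqref{N4}), and \eqref{N5} holds for a.a.\ $t$.
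\end{Definition}

\subsection{Existence and uniqueness in the class of weak solutions}

Global solutions near equilibrium were obtained by Matsumura and Nishida \cite{MN} for smooth data and by Hoff \cite{Hoff} for discontinuous data with bounded density. The large data theory rests on \emph{sequential stability}, the property that limits of solutions are solutions. For the barotropic pressure $\vr^\gamma$ it is due to Lions \cite{Lions} and, for $\gamma>3/2$, to Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Very recently Hong, Peng and Zhu \cite{HPZ} reached $\gamma>4/3$, see also Liu and Zhang \cite{LZ}. For small $\gamma$ the obstacle is a possible concentration of kinetic energy, studied by Hu \cite{Hu}. The existence theorems for heat conducting fluids \cite{BD,Fei,FN} use modified equations of state and non--constant transport coefficients. They do not cover \eqref{N1}--\eqref{N3}.

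As for uniqueness, the weak solutions of \cite{FN} agree with a strong solution during its life span, see \cite{FN12}. In the opposite direction, Buckmaster and Vicol \cite{BV} constructed non--unique solutions of the incompressible Navier--Stokes equations outside the Leray--Hopf class. Non--uniqueness within that class was shown by Albritton, Bru\'e and Colombo \cite{ABC} with a force, and by Hou, Wang and Yang \cite{HWY} without one. For compressible barotropic fluids, Li, Qu, Zeng and Zhang \cite{LQZZ} treated a weakened viscosity, and Huang and Zhou \cite{HZ} have just treated the classical one. These two results concern distributional solutions on which no energy inequality is imposed. To our knowledge, both uniqueness and sequential stability of weak solutions to \eqref{N1}--\eqref{N3} have remained open.

\subsection{Kinetic energy as a reservoir}

The prescribed entropy production in Theorem \ref{T1} follows an idea of Chiodaroli, Feireisl, Kreml and Markfelder \cite[Section 3]{CFKM} for the Euler system. They multiply the temperature by $\exp\tS(t)$, with $\tS$ non--decreasing, which adds $c_v\vr\tS'$ to the entropy production. The necessary heat is drawn from a reservoir of small scale kinetic energy. The stress of the reservoir is isotropic on average and adds up with the pressure to a function constant in space, so that no force results. Convex integration then turns the reservoir into an actual flow.

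In a viscous gas such a reservoir cannot consist of bounded oscillations. We use small dense \emph{pellets} instead. A pellet of mass $V^{-2}$, speed $V$ and radius $R$ has energy of order one and dissipates at the rate $RV^2$, which is small if $R\ll V^{-2}$. The main difficulty is thermal. Friction heats the surrounding gas to a temperature of order $V^2$, and the pressure in a pellet absorbing this heat would be far too large. We let the pellet evaporate, so that the outflow of gas keeps its core cold.

Several other ideas come from earlier work. Subsolutions with a positive Reynolds stress go back to De Lellis and Sz\'ekelyhidi \cite{DS}. Concentrated travelling building blocks appear in \cite{BCV}, and blocks producing a stress only on time average in Bru\'e, Colombo and Kumar \cite{BCK}. Temporal correctors were used by Cheskidov and Luo \cite{CL} and, with a correction of the density, in \cite{LQZZ}, where it is also stressed that errors cannot be hidden in the pressure. We dominate such errors by divergence--free positive tensors, a class studied by Serre \cite{Serre}.

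This construction answers two questions.

\subsubsection{Uniqueness and the form of the entropy production}

Theorem \ref{T1} provides initial data with uncountably many weak solutions. The inequality sign in \eqref{N4} is not responsible for this, since the solutions can be chosen to satisfy \eqref{N3}, and \eqref{N4} with equality. Alternatively, the defect in \eqref{N4} can be prescribed in the form $c_v\vr\tS'$ found in \cite{CFKM} for the inviscid gas.

\subsubsection{Sequential stability}

Theorem \ref{T2} shows that every smooth solution of \eqref{N1} and \eqref{N3} with constant total momentum is a strong limit of weak solutions with bounded energy. Sequential stability therefore fails for the perfect gas. The theorem also gives a dense set of large data with uncountably many weak solutions on $(0,T)$.

\bigskip

In Section \ref{S2} we state the theorems and reduce them to a single perturbation step. This step is carried out in Section \ref{S3}. Section \ref{S4} collects the conclusions and the questions left open.

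\section{Weak solutions with a given entropy production}\label{S2}

For a smooth non--decreasing function $\tS$ on $[0,T]$ we consider the balance laws
\begin{align}
c_v\big(\partial_t(\vr\vt)+\Div(\vr\vt\vu)\big)-\kappa\Delta\vt&=D-\vr\vt\Div\vu+c_v\tS'\vr\vt,\label{heat}\\
\partial_t(\vr s)+\Div(\vr s\vu)-\kappa\Delta\log\vt&=\frac D\vt+\kappa|\nabla\log\vt|^2+c_v\tS'\vr.\label{entr}
\end{align}
They are equivalent for smooth positive $\vr,\vt$ and smooth $\vu$ obeying \eqref{N1}. For $\tS=0$ they reduce to \eqref{N3} and to equality in \eqref{N4}. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. All our solutions satisfy $\operatorname{ess\,inf}\vr>0$ and
\begin{equation}\label{reg}
\begin{gathered}
\vr\in C([0,T];L^{4/3}),\quad \vu\in C([0,T];H^1),\quad \nabla\log\vt\in L^2((0,T)\times\Omega),\quad D/\vt\in L^1((0,T)\times\Omega),\\
\vt,\ \log\vt,\ \vr\vu,\ \vr\vt,\ \vr s,\ \vr\vt\vu,\ \vr s\vu,\ \vr\vt\Div\vu\in C([0,T];L^1).
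\end{gathered}
\end{equation}
For two triples $U=(\vr,\vt,\vu)$ and $U'$, let $d(U,U')$ be the sum of the distances between all the corresponding quantities in \eqref{reg}, each measured in the space indicated there. Note that $\vr|\vu|^2$ is not on this list.

\begin{Theorem}[\bf Non--uniqueness with given entropy production]\label{T1}
Let $0<\delta<T$ and $0<\varepsilon<1$. Let $\mathfrak S$ be a non--empty compact subset of $C^\infty[0,T]$ consisting of non--decreasing functions that vanish on $[0,\delta]$. Then there are initial data with $\vt_0\equiv1$,
\[
\|\vr_0-1\|_{4/3}+\|\vu_0\|_{H^1}<\varepsilon,\qquad
\intO{\frac12\vr_0|\vu_0|^2}<\varepsilon+c_v\max_{\tS\in\mathfrak S}\big(\exp\tS(T)-1\big),
\]
such that for every $\tS\in\mathfrak S$ there exist uncountably many weak solutions with these data that satisfy \eqref{heat} and \eqref{entr} in the sense of distributions. They belong to the class \eqref{reg}, they all coincide on $[0,\delta/2]$, and for every $t\in[0,T]$ they obey \eqref{N5} and
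\[
\vr(t,\cdot)\ge1-\varepsilon,\qquad\Big|\intO{\vr s(t,\cdot)}-c_v\tS(t)\Big|<\varepsilon .
\]
\end{Theorem}

The choice $\mathfrak S=\{0\}$ gives uncountably many energy conserving solutions of \eqref{N1}--\eqref{N3} themselves, with data arbitrarily close in energy to the state of rest.

\begin{Theorem}[\bf Limits of weak solutions]\label{T2}
\leavevmode
\begin{itemize}
\item[(a)] Let $\bar U=(\bar\vr,\bar\vt,\bar\vu)$, $\bar\vr,\bar\vt>0$, be a smooth solution of \eqref{N1} and \eqref{N3} in $[0,T]\times\Omega$ such that $\intO{\bar\vr\bar\vu}$ is constant. Then there are weak solutions $U_n$ of class \eqref{reg} with uniformly bounded total energy such that $d(U_n,\bar U)\to0$.
\item[(b)] Any smooth initial data with positive density and temperature can be approximated in $L^{4/3}\times L^\infty\times H^1$ by data $(\vr_0,\vt_0,\vu_0)$ admitting uncountably many weak solutions in $(0,T)\times\Omega$.
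\end{itemize}
In both cases the solutions satisfy \eqref{N3}, and \eqref{N4} with equality.
\end{Theorem}

\begin{Remark}\label{Rstab}
In (a) we may take $\bar\vu=0$, $\bar\vt=1$ and any smooth, positive, non--constant $\bar\vr=\bar\vr(x)$. This limit violates \eqref{N2}. The initial density, momentum and entropy converge strongly, while the initial kinetic energy is only bounded.
\end{Remark}

\subsection{Subsolutions}

The perturbations below change the initial data. To end up with many solutions for the same data, we perturb a whole family at once. Let $\cA$ be a compact metric space. A \emph{family} of smooth functions is a continuous map from $\cA$ into $C^\infty$. The parameter $a\in\cA$ is mostly omitted. We fix a family of non--decreasing profiles $\tS$ vanishing on $[0,\delta]$.

\begin{Definition}[\bf Subsolutions]
Let $0<\delta'\le\delta$. A \emph{$\delta'$--family} is a family of smooth $(\vr,\vt,\vu,\Rey)$ on $[0,T]\times\Omega$, independent of $a$ for $t\le\delta'$, where $\vr,\vt>0$, $\Rey$ is a symmetric matrix field, and \eqref{N1}, \eqref{heat} hold together with
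\begin{equation}\label{Reyn}
\partial_t(\vr\vu)+\Div\big(\vr\vu\otimes\vu+\vr\vt\I-\bS(\nabla\vu)+\Rey\big)=0 .
\end{equation}
Its energy is
\[
\cE(t,a)=\intO{\Big(\frac12\vr|\vu|^2+c_v\vr\vt+\frac12\tr\Rey\Big)} .
\]
We speak of a $\delta'$--family of \emph{subsolutions with energy $E$} if $\Rey$ is positive definite everywhere and $\cE\equiv E$.
\end{Definition}

\begin{Proposition}[\bf From subsolutions to solutions]\label{P1}
Let $(\bar U^a,\bar\Rey^a)$ be a $\delta$--family of subsolutions with energy $\bar E$, and let $\varepsilon>0$. Then there are weak solutions $U^a$, $a\in\cA$, which satisfy \eqref{heat}--\eqref{reg}, coincide on $[0,\delta/2]$, and depend $d$--continuously on $a$. Moreover $d(U^a,\bar U^a)<\varepsilon$, $\vr^a\ge\bar\vr^a-\varepsilon$, and for all $t$ the total energy equals a constant in $[\bar E,\bar E+\varepsilon]$.
\end{Proposition}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
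Consider a family of smooth solutions $\bar U$ of \eqref{N1} and \eqref{heat}, with positive density and temperature and constant total momentum, independent of $a$ for $t\le\delta$. Solve $\Delta\mathbf v=\partial_t(\bar\vr\bar\vu)$ and put
\begin{equation}\label{start}
\bar\Rey=\lambda(t,a)\I+\bS(\nabla\bar\vu)-\bar\vr\bar\vu\otimes\bar\vu-\bar\vr\bar\vt\I-\big(\nabla\mathbf v+\nabla\mathbf v^T-\Div\mathbf v\,\I\big),
\end{equation}
where $\lambda$ is determined by the condition $\cE\equiv\bar E$. Then \eqref{Reyn} holds, and $\bar\Rey>0$ if $\bar E$ is large. For a one--point set $\cA$ and $\tS=0$, Proposition \ref{P1} gives Theorem \ref{T2}(a).

For Theorem \ref{T1} take $a=(\tS,\xi)\in\cA=\mathfrak S\times[0,1]$ and
\[
\bar\vr=1,\qquad\bar\vu=\xi\,\zeta(t)\sin(2\pi x_1)\mathbf e_2,
\]
with a smooth $\zeta\not\equiv0$ vanishing on $[0,\delta]$. Let $\bar\vt>0$ solve the linear parabolic equation \eqref{heat} with $\bar\vt(0,\cdot)=1$. As $\zeta\to0$ in $C^\infty$, uniformly in all variables,
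\[
\bar\vt\to\exp\tS(t),\qquad\bar\Rey\to\frac23\big(\bar E-c_v\exp\tS(t)\big)\I .
\]
This limit is the reservoir of \cite{CFKM}. We fix $\bar E=c_v\max_{\mathfrak S}\exp\tS(T)+\varepsilon/2$, then a small $\zeta$, and apply Proposition \ref{P1} with a sufficiently small error. The construction never alters the initial temperature, see Proposition \ref{P2}. The velocities obtained for $\xi=0$ and $\xi=1$ differ, so by continuity in $\xi$ there are uncountably many solutions for each $\tS$.

For Theorem \ref{T2}(b), let $(\vr_*,\vt_*,\vu_*)$ be the given data and $\delta=T/2$. Solve \eqref{N1} and \eqref{N3} with these data and the velocity $\vu=\vu_*+\xi\zeta(t)\sin(2\pi x_1)\mathbf e_2$, where $\zeta$ is so large that $\|\nabla\vu(T)\|_2$ differs for $\xi=0$ and $\xi=1$. Both equations and this norm are invariant under $(\vr,\vt,\vu)\mapsto(\vr,\vt,\vu+\dot Y)(t,x-Y(t))$. We choose $Y$ with $Y(0)=\dot Y(0)=0$ so that the total momentum becomes constant. Then \eqref{start} and Proposition \ref{P1} apply as before.
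\end{proof}

\subsection{Convex integration}

A matrix field is called \emph{simple} if it is a finite sum
\begin{equation}\label{simple}
\Rey_0=\sum_{j\ge1}\Rey_j1_{Q_j},\qquad Q_j=x_j+A_j(-1,1)^3,\qquad A_j=(\sigma_j\Rey_j)^{1/2}\le\I,
\end{equation}
with constant positive definite matrices $\Rey_j$, numbers $\sigma_j>0$, and disjoint cells $Q_j\subset(0,1)^3$. Primes on $\vr,\vt,\vu$ and on quantities derived from them will denote the perturbed fields.

\begin{Proposition}[\bf Perturbation step]\label{P2}
There is an absolute constant $c_0\in(0,\frac12]$ with the following property. Let $(U,\Rey)$ be a $\delta'$--family and $\Rey_0$ a simple field. Let $w$ be a family of smooth positive functions of $t\in\R$, independent of $a$ for $t\le\delta''$, where $\delta''>\delta'$. Then for each $\varepsilon>0$ there is a $\delta'$--family $(U',\Rey')$ with $\vt'(0,\cdot)=\vt(0,\cdot)$ such that, for all $t$ and $a$,
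\begin{gather}
d(U',U)<\varepsilon,\qquad\vr'>\vr-\varepsilon,\qquad|\cE'-\cE|<\varepsilon,\qquad\Rey'\ge\Rey-w^2\Rey_0-\varepsilon\I,\label{Pa}\\
\Big|\intO{\tr(\Rey-\Rey')}-2c_0w^2\intO{\tr\Rey_0}\Big|<\varepsilon,\label{Pb}\\
\|\vr'\vu'\otimes\vu'-\vr\vu\otimes\vu\|_1<2c_0w^2\intO{\tr\Rey_0}+\varepsilon .\label{Pc}
\end{gather}
\end{Proposition}

\begin{Remark}[\bf Partitions of unity]\label{Rpu}
Suppose that $[0,T]\times\cA$ is covered by relatively open sets, and that each slice $\{t\}\times\cA$ with $t\le t_0$ lies in one of them. Then there is a finite subordinate partition of unity on $[0,T]\times\cA$, consisting of families $\gamma_i\ge0$ in $C^\infty(\R)$ that are independent of $a$ for $t\le t_0$. Indeed, take bump functions of $t$ alone around these slices, take products of bump functions of $t$ and of $a$, supported in $\{t>t_0\}$, around the other points, and normalize.
\end{Remark}

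\begin{proof}[Proof of Proposition \ref{P1}]
Let $\delta=\delta_0>\delta_1>\dots>\delta/2$, and let $\varepsilon_k>0$ have a small sum, in particular less than $\min\bar\vr$. Suppose that $(U,\Rey)=(U^{(k)},\Rey^{(k)})$ is a $\delta_k$--family of subsolutions with energy $E_k$, the initial one being given.

Fix $(t,a)$ and divide $\Omega$ into small cubes. In each cube let $\Rey_j$ be half the value of $\Rey$ at the centre, and fill at least nine tenths of the cube with small cells of the shape \eqref{simple}. The resulting simple field satisfies
\[
\Rey_0\le\frac34\Rey,\qquad\intO{\tr\Rey_0}\ge\frac14\intO{\tr\Rey}
\]
in a neighbourhood of $(t,a)$, and in a neighbourhood of $\{t\}\times\cA$ if $t\le\delta_k$. Remark \ref{Rpu} yields finitely many pairs $(\gamma_i,\Rey_0^i)$. For $w_i=(\gamma_i+\epsilon)^{1/2}$ with a small $\epsilon>0$ we have, everywhere,
\[
\sum_iw_i^2\Rey_0^i\le\frac78\Rey,\qquad\sum_iw_i^2\intO{\tr\Rey^i_0}\ge\frac14\intO{\tr\Rey}.
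\]
Apply Proposition \ref{P2} successively to the pairs $(w_i,\Rey_0^i)$, with $\delta'=\delta_{k+1}$ and with errors whose sum is less than $\varepsilon_k$ and than the least eigenvalue of $\Rey/8$. The outcome has $\Rey'>0$ and $|\cE'-E_k|<\varepsilon_k$. Adding $\frac23(E_k+\varepsilon_k-\cE')\I$ to $\Rey'$ does not affect \eqref{Reyn}. We obtain a $\delta_{k+1}$--family of subsolutions with energy $E_{k+1}=E_k+\varepsilon_k$. With $e_k=\sup_{t,a}\intO{\tr\Rey^{(k)}}$, it satisfies
\begin{gather*}
d(U^{(k+1)},U^{(k)})\le\varepsilon_k,\qquad\vr^{(k+1)}\ge\vr^{(k)}-\varepsilon_k,\qquad e_{k+1}\le(1-c_0/2)e_k+5\varepsilon_k,\\
\big\|(\vr\vu\otimes\vu)^{(k+1)}-(\vr\vu\otimes\vu)^{(k)}\big\|_1\le e_k+\varepsilon_k .
\end{gather*}

Hence $\sum_ke_k<\infty$. Uniformly in $a$, every quantity in \eqref{reg} converges in its space, $(\vr\vu\otimes\vu)^{(k)}$ converges in $C([0,T];L^1)$, and $\Rey^{(k)}\to0$ in the same space. Subsequences converging almost everywhere identify all limits with the corresponding functions of the limit $(\vr,\vt,\vu)$. We can thus pass to the limit in the weak forms of \eqref{N1}, \eqref{Reyn}, \eqref{heat}, \eqref{entr}, including the initial values, and in $\cE\equiv E_k$. Since $\tS'\ge0$, \eqref{entr} implies \eqref{N4}.
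\end{proof}

\section{Evaporating pellets}\label{S3}

It remains to prove Proposition \ref{P2}. We fix two smooth, radial, radially non--increasing functions on $\R^3$. The cut--off $\chi_0$ equals $1$ on the ball $B_1$ and vanishes outside $B_2$. The probability density $\psi$ is a multiple of $\exp(-1/(1-|y|^2))1_{B_1}$, and $\psi_h=h^{-3}\psi(\cdot/h)$. The exponent $\alpha>3/2$ is given by
\[
\frac3\alpha=2-\frac1{500}.
\]

\subsection{Auxiliary results}

The first lemma provides the tracks of the pellets.

\begin{Lemma}\label{Lcurve}
There are a compact set $K_0\subset\{0<y_1<y_2<y_3<1\}$ and a constant $C_0$ such that for each $0<\ell<1/2$ there is a smooth curve $\Gamma:\R\to K_0$ with $|\Gamma'|=1$, $|\Gamma''|\le C_0$ and
\[
|\{\xi\in I:\Gamma(\xi)\in\mathcal O\}|\le C_0|I|\,|\mathcal O|
\]
for each interval $I$ of length at least $\ell^{-2}$ and each ellipsoid $\mathcal O$ whose semi--axes are at least $\ell$.
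\end{Lemma}

\begin{proof}
Let $n=\lceil1/\ell\rceil$. Run through the grid $\{1/n,\dots,1\}^2$ by steps of length $1/n$, visiting each point once, and then run backwards, resting for a unit time at each visit. Mollify this $2n^2$--periodic step function at unit scale to get $Y(\theta)$, and put
\[
\gamma(\theta)=\big((1+Y_1)\cos\theta,\ (1+Y_1)\sin\theta,\ Y_2\big).
\]
Then $|\gamma'|\ge1$ and $|\gamma|+|\gamma'|+|\gamma''|\le C$. If $\gamma(\theta)$ lies in a given ball of radius $O(\ell)$, then $Y(\theta)$ lies in a disc of radius $O(\ell)$, which confines $\theta$ to $O(1)$ unit intervals per period. In addition, $\theta$ lies modulo $2\pi$ in an arc of length $O(\ell)$. So the ball is occupied for a fraction $O(\ell^3)$ of the period. A fixed similarity and parametrization by arc length give $\Gamma$, with the asserted bound for balls of radius $\ell$. For an ellipsoid use $1_{\mathcal O}\le|B_\ell|^{-1}\int_{\mathcal O+B_\ell}1_{B_\ell(z)}\D z$ and $|\mathcal O+B_\ell|\le8|\mathcal O|$.
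\end{proof}

Next comes De Giorgi's estimate. What matters is that it needs no upper bound on the density or the velocity.

\begin{Lemma}\label{LDG}
Let $\vr\ge\underline\vr>0$ and $\vu$ be a smooth solution of \eqref{N1}, and let a smooth $z$ satisfy $c_v\vr(\partial_tz+\vu\cdot\nabla z)-\kappa\Delta z\le g$. Then
\[
\max z\le\max z(0,\cdot)+C\sup_t\|g\|_\alpha,\qquad C=C(\underline\vr,c_v,\kappa,T).
\]
\end{Lemma}

\begin{proof}
Let $G=\sup_t\|g\|_\alpha$, let $\alpha'<3$ be the conjugate exponent, and let $p=\frac23(2+3/\alpha')>2$. Since $2/p+3/(p\alpha')=3/2$, we have $L^\infty L^2\cap L^2H^1\subset L^pL^{p\alpha'}$. For $k\ge\max z(0,\cdot)$ put $v=(z-k)_+$ and $I(k)=\|1_{\{z>k\}}\|_{L^1L^{\alpha'}}$. Testing with $v$ and using \eqref{N1}, we get
\[
\|v\|^2_{L^pL^{p\alpha'}}\le C\big(\|v\|^2_{L^\infty L^2}+\|\nabla v\|_{L^2L^2}^2\big)\le CG\|v\|_{L^1L^{\alpha'}}\le CG\|v\|_{L^pL^{p\alpha'}}I(k)^{1-1/p}.
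\]
Thus $I(k')\le(CG/(k'-k))^pI(k)^{p-1}$ for $k'>k$. As $p-1>1$ and $I\le T$, iteration over the levels $\max z(0,\cdot)+C'G(1-2^{-n})$, with $C'$ large, shows that $I$ vanishes at the limit level.
\end{proof}

Errors in the stress will be measured by the energy needed to dominate them. For $g\in C(\Omega)$ let
\[
\|g\|_*=\inf\Big\{\intO{\tr\mathbb M}\ \Big|\ \mathbb M\text{ smooth and symmetric},\ \Div\mathbb M=0,\ \mathbb M\ge|g|\I\Big\}.
\]
This norm is translation invariant and monotone in $|g|$, and $3\|g\|_1\le\|g\|_*\le3\|g\|_\infty$. In particular Minkowski's integral inequality holds for it. We have
\begin{equation}\label{star}
\|f*g\|_*\le\|f\|_1\|g\|_*,\qquad\|g\|_*\le Ch^2\|g\|_\infty\ \text{ if $g$ is supported in a ball of radius $h$}.
\end{equation}
For the second bound, with $h<1/4$ and the ball centred at the origin, use the three periodic tubes $\sum_i\chi_0((x-x_i\mathbf e_i)/h)\,\mathbf e_i\otimes\mathbf e_i$.

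Finally we need two radial tensors. For a smooth radial $g=g(|y|)$ and $\vf\in\R^3$ put
\begin{align*}
\mathbb T[g,\vf](y)&=(\vf\cdot y)\Big(g\,\I-\frac{y\otimes y}{|y|^5}\int_0^{|y|}g'(\xi)\xi^3\D\xi\Big),\\
\mathbb Q(y)&=g_0\I-\frac{y\otimes y}{|y|^4}\int_0^{|y|}g_0'(\xi)\xi^2\D\xi,\qquad g_0=\chi_0(\cdot/2),\qquad\mathbb Q_h=h^{-2}\mathbb Q(\cdot/h).
\end{align*}
Both are smooth, and differentiation gives
\begin{equation}\label{divTQ}
\Div\mathbb T[g,\vf]=g\,\vf,\qquad\Div\mathbb Q_h=0.
\end{equation}
Integration by parts in $\xi$ shows that $|\mathbb T[g,\vf]|\le C|\vf||y|\|g\|_\infty$. It also shows, for a probability density $g$ supported in $B_h$, that
\begin{equation}\label{outer}
\mathbb T[g,\vf]=\frac3{4\pi}(\vf\cdot y)\frac{y\otimes y}{|y|^5}\ \text{ for }|y|\ge h,\qquad
\mathbb Q_h\ge\begin{cases}h^{-2}\I,&|y|\le2h,\\ |y|^{-4}y\otimes y,&|y|\ge2h.\end{cases}
\end{equation}
Moreover $|\mathbb Q_h|\le C(h+|y|)^{-2}$, and for $|y|\ge4h$ the tensor $\mathbb Q_h$ is a multiple of $|y|^{-4}y\otimes y$ that does not depend on $h$.

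\subsection{Convex integration ansatz}

All scales are powers of one large number $N$:
\begin{equation}\label{par}
\begin{gathered}
V=N^{100},\qquad r=V^{-2}N^{-4},\qquad\nu=V^{-2}N^{-3},\qquad R=V^{-2}N^{-2},\qquad\ell=N^{-10},\qquad\tau=N^{-60},\\
F=N^9,\qquad\Theta=V^2N,\qquad P=V^{-2}r^{-3}=V^4N^{12},\qquad\Lambda=3\log V .
\end{gathered}
\end{equation}
Here $V$ is the speed of a pellet, $R$ its radius, $r$ the radius of its core, and $\nu$ its rate of evaporation. The numbers $\Theta$ and $P$ will bound the temperature and the pressure.

Constants $c,C>0$ may depend on the data of Proposition \ref{P2}, but not on $N,t,x,a$. We write $f\lesssim g$ if $f\le C(\log N)^Cg$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in $t,x,a$. We always take $N$ large.

For each cell $Q_j$ and each of the $48$ signed permutation matrices $O$ there is one pellet. Its position and mass, for $-1\le t\le T+1$, are
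\[
X(t)=x_j+A_jO\,\Gamma\Big(V\int_0^tw\Big),\qquad M(t)=\frac{c_0\det A_j}{\sigma_jV^2}-\nu t ,
\]
with $\Gamma$ from Lemma \ref{Lcurve}. The constant $c_0$ is fixed in Section \ref{Smom}. A sum without index runs over all pellets. For a given pellet we write $y=x-X(t)$ and $\ly=r+|y|$. The tracks lie in disjoint compact subsets of the cells that do not depend on $N$, and
\begin{equation}\label{speed}
cV\le|\dot X|\le CV,\qquad|\ddot X|\le CV^2,\qquad|\vf|\le C\quad\text{for }\vf=\frac{\mathrm d}{\mathrm dt}(M\dot X).
\end{equation}
Since $\sum_OO\Gamma'\otimes O\Gamma'=16\,\I$ and $|Q_j|=8\det A_j$,
\begin{equation}\label{kin}
\sum M|\dot X|^2=2c_0w^2\intO{\tr\Rey_0}+o(1).
\end{equation}

\subsubsection{Equation of continuity}

\emph{The pellet.} Its profile is the radially non--increasing probability density
\[
\varphi(y)=c_\varphi\big(e^{-\Lambda|y|^2/r^2}+V^{-5/2}\big)\psi(y/R),\qquad cr^{-3}\le c_\varphi\lesssim r^{-3}.
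\]
At least half of its mass lies in $B_r$. We put $b=M\varphi(y)$. The mass and the momentum of the pellet are borrowed from a wide and shallow hole $\hat b=M\psi_\ell(y)$.

\emph{Evaporation.} Let $\Psi_e(y)$ be the radial solution of $\Delta\Psi_e=\nu(\varphi-\psi_R)$ supported in $\overline{B_R}$. Its gradient is
\[
\vj_e=\frac{\nu\,y}{4\pi|y|^3}\int_{B_{|y|}}(\varphi-\psi_R).
\]
The integral is non--negative because $\varphi/\psi_R$ is radially non--increasing. It is $\lesssim\min\{1,|y|^3/r^3\}$, and it is at most $C\psi(y/R)$ for $|y|\ge R/2$. For $|y|\le r$ it is at least $\frac12|y|^3/r^3-C|y|^3/R^3$. Monotonicity also gives $\varphi+\psi_R\lesssim\ly^{-3}\psi(y/R)$. Therefore
\begin{equation}\label{je}
\vj_e\cdot\nabla b\le0,\qquad|\vj_e|+\ly|\nabla\vj_e|\lesssim\frac\nu{\ly^2}\psi(y/R),\qquad\vj_e\cdot y\ge c\,\frac{\nu|y|^2}{r^3}\ \text{ for }|y|\le r.
\end{equation}

\emph{The wake.} The gas evaporated at time $t'$ stays at $X(t')$ and spreads with unit speed. Let $\hat\psi$ be the radial function supported in $\overline{B_1}$ with $\nabla\hat\psi=-y\psi$, and scale it like $\psi$. With $h=R+t-t'$ put
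\[
\omega=\sum\nu\int_{t-1/8}^t\psi_h(x-X(t'))\D t',\qquad\Psi_\omega=-\sum\nu\int_{t-1/8}^th\,\hat\psi_h(x-X(t'))\D t',\qquad\vj_\omega=\nabla\Psi_\omega .
\]
The oldest part of the wake is returned to the hole by means of the mean--free solution of
\[
\Delta\Psi_0=\sum\nu\big(\psi_{R+1/8}(x-X(t-1/8))-\psi_\ell(y)\big).
\]
Let $\Psi=\sum\Psi_e+\Psi_\omega+\Psi_0$. As $\partial_h\psi_h=\Delta(h\hat\psi_h)$, we have
\begin{equation}\label{wakeeq}
\partial_t\omega+\Delta\Psi=\sum\nu(\varphi-\psi_\ell)(y).
\end{equation}

\emph{The confining stress and the corrector.} Put
\[
\mathbb P=\chi_0\Big(\frac y{4\ell}\Big)\big(F\mathbb Q_R-\mathbb T[\varphi,\vf]\big)(y),\qquad
\hat{\mathbb P}=\chi_0\Big(\frac y{4\ell}\Big)\big(F\mathbb Q_\ell-\mathbb T[\psi_\ell,\vf]\big)(y).
\]
The two brackets agree for $|y|\ge4\ell$. Hence \eqref{divTQ} gives
\begin{equation}\label{pelmom}
\partial_t\big((b-\hat b)\dot X\big)+\Div\big((b-\hat b)\dot X\otimes\dot X+\mathbb P-\hat{\mathbb P}\big)=0 .
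\end{equation}
On $B_{2R}$ we have $|\mathbb T[\varphi,\vf]|\lesssim Rr^{-3}=N^6R^{-2}$. Since $FR^{-2}=NP$, \eqref{outer} and \eqref{speed} yield
\begin{equation}\label{conf}
\mathbb P\ge\frac12NP\,1_{\{|y|\le2R\}}\I,\qquad\|\mathbb P\|_1+\|\hat{\mathbb P}\|_1\lesssim F\ell=N^{-1}.
\end{equation}
Let $\mathbb Y=\sum(\hat b\,\dot X\otimes\dot X+\hat{\mathbb P})$, so that $|\nabla^k\mathbb Y|\le C_k\ell^{-3-k}$. Fix an even probability density $\beta\in C_c^\infty(-1,1)$. The Lipschitz function $\beta^\sharp=t_+-\beta*t_+$ is supported in $[-1,1]$, and its second derivative is the Dirac mass minus $\beta$. With convolutions in time, set
\[
\overline{\mathbb Y}=\tau^{-1}\beta(\cdot/\tau)*\mathbb Y,\qquad\mathbb H=\tau\beta^\sharp(\cdot/\tau)*\mathbb Y,\qquad\text{so that}\quad\partial_t^2\mathbb H=\mathbb Y-\overline{\mathbb Y}.
\]

\emph{The new density and velocity.} With $\vm=\vr\vu$ we define
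\begin{align*}
\tilde\vr&=\vr-\sum\hat b+\Div\Div\mathbb H,&\vr'&=\tilde\vr+\omega+\sum b,\\
\tilde\vm&=\vm-\sum\hat b\dot X-\Div\partial_t\mathbb H+\nabla\Psi_0,&\vm'&=\tilde\vm+\vj_\omega+\sum(b\dot X+\vj_e),
\end{align*}
and $\tilde\vu=\tilde\vm/\tilde\vr$, $\vu'=\vm'/\vr'$. By \eqref{wakeeq} and $\dot M=-\nu$, the pair $(\vr',\vu')$ solves \eqref{N1}. Moreover
\begin{equation}\label{amb}
\|\tilde\vr-\vr\|_{C^1(\Omega)}+\|\tilde\vm-\vm\|_{C^1(\Omega)}+\|\partial_t\Psi_0\|_\infty\lesssim V^{-1}\ell^{-4}+\tau\ell^{-5}+\tau^2\ell^{-6}\lesssim N^{-10}.
\end{equation}
In particular $\vr'\ge\vr-o(1)\ge c$.

\subsubsection{Bounds for the density and the velocity}

For $k=0,1$ let
\[
\omega_k=\sum\nu\int_{t-1/8}^th^{-3-k}\chi_0\Big(\frac{x-X(t')}h\Big)\D t' .
\]
The explicit form of $\psi$ gives $|\nabla\psi|\le C\psi(1+\log^2\psi)\lesssim\psi+V^{-10}$. Consequently
\begin{equation}\label{w1}
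|\vj_\omega|\le\omega\lesssim\omega_0\le\omega_1,\qquad|\nabla\omega|+|\nabla\vj_\omega|\lesssim\min\{\omega_1,(1+\omega)/R\}.
\end{equation}
By Minkowski's inequality and \eqref{star},
\begin{equation}\label{w2}
\|\omega_0\|_*+\|\omega_0\|_{4/3}+\|\omega_1\|_1\lesssim\nu,\qquad\|\omega_1\|_*\lesssim\frac\nu R=N^{-1},\qquad\|\omega_1\|_\alpha\lesssim\nu R^{3/\alpha-3}\le N^{-1/2}.
\end{equation}
We also claim that
\begin{equation}\label{w3}
V(1+\omega_k)\le C\nu R^{-2-k},\qquad k=0,1.
\end{equation}
Fix $(t,x)$ and a pellet. By \eqref{speed}, $|X(t')-X(t'')|\ge cV|t'-t''|$ on $[t-c/V,t]$. Let $h_0$ be the least value of $h$ for which $t'$ is in this interval and $|x-X(t')|\le2h$. Any other such value satisfies $cV(h-h_0)\le2(h+h_0)$, whence $h-h_0\le Ch_0/V$. These times contribute at most $C\nu h_0^{-2-k}/V$ to $\omega_k$. The earlier times contribute at most $C\nu V^{2+k}$. As $h_0\ge R$, $R\le V^{-2}$ and $V\le\nu R^{-2}$, \eqref{w3} follows.

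\begin{Lemma}\label{Lvel}
Let $q=\vr\Div\vu$ and $q'=\vr'\Div\vu'$. Outside all the balls $\{|y|<R\}$,
\begin{equation}\label{out}
\vr'|\vu'-\tilde\vu|\lesssim\omega,\qquad|\nabla(\vu'-\tilde\vu)|\lesssim\min\{\omega_1,R^{-1}\},\qquad|q'-q|\lesssim N^{-10}+\omega_1 .
\end{equation}
In each ball $\{|y|\le2R\}$ the relative mass flux $\vJ=\vr'(\vu'-\dot X)$ satisfies
\begin{gather}
|\vJ-\vj_e|\lesssim\frac\nu{R^2},\qquad|\vu'|+\ly|\nabla\vu'|\lesssim V,\qquad|\vJ|+\ly\vr'|\nabla\vu'|\lesssim\frac\nu{\ly^2},\label{in}\\
(\nu\varphi-q')_+\lesssim\frac\nu{R^2\ly}.\label{qin}
\end{gather}
\end{Lemma}

\begin{proof}
Outside the balls we have $\vr'=\tilde\vr+\omega$ and $\vr'(\vu'-\tilde\vu)=\vj_\omega-\omega\tilde\vu$. Hence $\vr'|\nabla(\vu'-\tilde\vu)|\lesssim\omega+|\nabla\omega|+|\nabla\vj_\omega|$, and \eqref{out} follows from \eqref{amb} and \eqref{w1}.

In a ball we have $\vJ=\vj_e+\vJ_1$ with $\vJ_1=\tilde\vm+\vj_\omega-(\tilde\vr+\omega)\dot X$. By \eqref{w1} and \eqref{w3},
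\[
|\vJ_1|+R|\nabla\vJ_1|\lesssim V(1+\omega)\lesssim\min\{V\vr',\nu R^{-2}\}.
\]
Since $b\ge cPV^{-5/2}\psi(y/R)$ and $\nu r^{-2}=V^2N^5\le PV^{-3/2}$, \eqref{je} gives
\[
|\vj_e|+\ly|\nabla\vj_e|\lesssim\min\{V\vr',\nu\ly^{-2}\}.
\]
The logarithmic gradient of $e^{-\Lambda|y|^2/r^2}+V^{-5/2}$ is $\lesssim\ly^{-1}$, because $e^{-\Lambda}=V^{-3}$. With the bound on $\nabla\psi$ and \eqref{w1}, this gives $|\nabla\log\vr'|\lesssim\ly^{-1}$. Now \eqref{in} follows from $\vu'=\dot X+\vJ/\vr'$.

Finally, \eqref{N1} shows that $q'=-(\partial_t+\dot X\cdot\nabla)\vr'-\vJ\cdot\nabla\log\vr'$, that is,
\[
q'=\nu\varphi-\frac{\vj_e\cdot\nabla b}{\vr'}-\Big(\partial_t+\dot X\cdot\nabla+\frac{\vj_e}{\vr'}\cdot\nabla\Big)(\tilde\vr+\omega)-\vJ_1\cdot\nabla\log\vr' .
\]
The second term is non--negative. In the ball, $\partial_t(\tilde\vr+\omega)=\nu\psi_R-\Div(\tilde\vm+\vj_\omega)$, so the modulus of the third term is $\lesssim\nu R^{-3}+V(1+\omega_1)\lesssim\nu R^{-3}$. That of the last term is $\lesssim\nu R^{-2}\ly^{-1}$. This proves \eqref{qin}.
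\end{proof}

We have $\|b\|_{4/3}\lesssim V^{-2}r^{-3/4}$, $\|b\dot X\|_1\lesssim V^{-1}$ and $\|\vj_e\|_1\lesssim\nu R$. Combining this with the lemma, \eqref{amb} and \eqref{w2}, we obtain
\begin{equation}\label{close1}
\|\vr'-\vr\|_{4/3}+\|\vm'-\vm\|_1\lesssim N^{-10},\qquad\|\vu'-\vu\|_{H^1}^2\lesssim N^{-20}+V^2R+R^{-1}\|\omega_1\|_1\lesssim N^{-1}.
\end{equation}
Using $\min\{\omega_1,R^{-1}\}^2\le R^{1/\alpha-2}\omega_1^{1/\alpha}$ and $r^{-1/500}\le N^{1/2}$, we also get
\begin{equation}\label{Dq}
\|D'\|_\alpha\lesssim1+V^2r^{3/\alpha-2}+R^{2/\alpha-2}\lesssim V^2N^{1/2},\qquad\|q'\|_\alpha\lesssim1+\nu r^{3/\alpha-3}\lesssim N^{3/2}.
\end{equation}

\subsubsection{Internal energy balance}

We define $\vt'$ as the solution of the linear problem
\begin{equation}\label{temp}
\mathcal L\vt':=c_v\vr'(\partial_t\vt'+\vu'\cdot\nabla\vt')-\kappa\Delta\vt'+(q'-c_v\tS'\vr')\vt'=D',\qquad\vt'(0,\cdot)=\vt(0,\cdot).
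\end{equation}
It is smooth and positive and depends continuously on $a$. Thus $U'=(\vr',\vt',\vu')$ satisfies \eqref{heat}. If $\tau<\delta''-\delta'$, then $U'$ is independent of $a$ for $t\le\delta'$.

\begin{Lemma}[\bf The core stays cold]\label{Lcold}
We have $\vt'\le\Theta$ and $|\log\vt'|\le N^2$ everywhere. In each ball $\{|y|\le2R\}$ we have $\vr'\vt'\lesssim P$.
\end{Lemma}

\begin{proof}
By \eqref{out}, \eqref{qin} and \eqref{w2}, $q'\ge-C-g$ with $g\ge0$ and $\|g\|_\alpha\lesssim\nu R^{3/\alpha-3}\le N^{-1/2}$. For a large constant $K$, the function $z=e^{-Kt}\vt'$ therefore satisfies the hypothesis of Lemma \ref{LDG} with the right--hand side $D'+g\max z$. The second summand is absorbed, and \eqref{Dq} gives $\vt'\lesssim V^2N^{1/2}$. Hence $\vt'\le\Theta$. The function $z=-\log\vt'$ satisfies the same hypothesis with the right--hand side $q'$, so $-\log\vt'\lesssim N^{3/2}$.

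In the moving ball $\{|y|\le r\}$ consider the barrier
\[
W=K\exp\big(Kt+\Lambda|y|^2/r^2\big),\qquad K=1+\max\vt+\max\tS' .
\]
It dominates $\vt'$ for $t=0$, and also for $|y|=r$, where $W\ge V^3\ge\Theta$. By \eqref{in} and \eqref{qin},
\[
\frac{\mathcal LW}W\ge\frac{2c_v\Lambda}{r^2}\vJ\cdot y+q'-\kappa\frac{\Delta W}W\ge\frac{2c_v\Lambda}{r^2}\vj_e\cdot y+\nu\varphi-C(\log N)^C\Big(\frac\nu{R^2r}+\frac1{r^2}\Big).
\]
The first two terms on the right are non--negative. The first is at least $c\nu r^{-3}$ if $\Lambda|y|^2\ge r^2$, by \eqref{je}, and the second is at least $c\nu r^{-3}$ otherwise. The last bracket is at most $2N^{-1}\nu r^{-3}$. Hence $\mathcal LW\ge c\nu r^{-3}W$. On the other hand $\vr'W\ge bW\ge cP$, so \eqref{in} gives
\[
\frac{D'}W\lesssim\frac{\nu^2}{r^6(\vr')^2W}\lesssim\frac{\nu^2}{r^6P}=N^{-3}\frac\nu{r^3}.
\]
Thus $\mathcal LW\ge D'$, and $\vt'\le W$ by the comparison principle.

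It follows that $e^{-\Lambda|y|^2/r^2}\vt'\le C$ for $|y|\le r$. For $|y|\ge r$ the same holds because $\Theta\le V^3$. The rest of the density in the ball is $\lesssim PV^{-5/2}+1+\omega\lesssim PV^{-5/2}$ by \eqref{w3}, and $\Theta\le V^{5/2}$. This proves the pressure bound.
\end{proof}

Away from the pellets the pressure is not uniformly close to $\vr\vt$, because each pellet leaves a hot trail. It is, however, close in the norm $\|\cdot\|_*$. From now on let
\[
\chi=\sum\chi_0(y/R),\qquad z=(1-\chi)\vt',\qquad\Pi=\vr'z-\vr\vt .
\]

\begin{Lemma}[\bf Pressure outside the pellets]\label{Lpress}
We have $\|\Pi\|_*\lesssim N^{-1}$. Moreover $\vt'$, $\vr'\vt'$, $\vr'\vt'\vu'$, $q'\vt'$ differ from $\vt$, $\vr\vt$, $\vr\vt\vu$, $q\vt$ by $o(1)$ in $C([0,T];L^1)$.
\end{Lemma}

\begin{proof}
Let $\mathcal Bg=\kappa\Delta(g/\vr)-c_v\Div(g\vu)-g\Div\vu$. The coefficients of this operator do not depend on $N$. Multiply \eqref{temp} by $1-\chi$ and subtract equation \eqref{heat} for $U$. Since $z-\vt=(\Pi-g_2)/\vr$ with $g_2$ as below, the result is
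\begin{equation}\label{Pieq}
c_v\partial_t\Pi-\mathcal B\Pi-c_v\tS'\Pi=-\mathcal Bg_2+\Div\mathbf g_1+g_0,
\end{equation}
where
\begin{gather*}
g_2=(\vr'-\vr)z,\qquad\mathbf g_1=-c_v(\vm'-\vm)z+2\kappa\vt'\nabla\chi,\\
g_0=(1-\chi)D'-D-(q'-q)z-c_v\vt'(\vr'\partial_t\chi+\vm'\cdot\nabla\chi)-\kappa\vt'\Delta\chi .
\end{gather*}

Let $L=1+\sup_t\|\Pi\|_*$. As $\vr'\ge c$, we have $\|z\|_1\le\|z\|_*\le CL$. The functions $1-\chi$ and $\nabla\chi$ vanish in the balls $\{|y|<R\}$, and $|\vr'\partial_t\chi+\vm'\cdot\nabla\chi|=|\vJ\cdot\nabla\chi|\lesssim\nu R^{-3}$ by \eqref{in}. We use $\vt'\le\Theta$ in the terms containing the wake or a derivative of $\chi$. Then \eqref{amb}, \eqref{w2} and \eqref{out} give
\begin{align*}
\|g_2\|_*+\|\mathbf g_1\|_1+\|(q'-q)z\|_1&\lesssim N^{-10}L+\Theta\nu+\Theta R^2,\\
\|(1-\chi)D'-D\|_1&\lesssim N^{-10}+R^3+\nu/R,\\
\|\vt'(\vr'\partial_t\chi+\vm'\cdot\nabla\chi)\|_1+\|\vt'\Delta\chi\|_1&\lesssim\Theta\nu+\Theta R .
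\end{align*}
Since $\Theta\nu\le\Theta R=N^{-1}$, all these quantities are $\lesssim N^{-1}L$. Also $\|\Pi(0,\cdot)\|_*\lesssim N^{-10}$, because $\vt'=\vt$ initially.

We need in addition a crude pointwise bound. Divide \eqref{temp} by $c_v\vr'$. For some fixed $n_1$, the diffusion coefficient is at least $N^{-n_1}$, while the coefficients and the source are bounded by $N^{n_1}$ in $C^3(\Omega)$. Differentiating three times and testing with $-\Delta\nabla^3\vt'$, we get
\[
\frac{\mathrm d}{\mathrm dt}\|\nabla^4\vt'\|_2^2+N^{-n_1}\|\nabla^5\vt'\|_2^2\le N^{n_2}\big(1+\|\vt'\|_{H^4}^2\big).
\]
The interpolation inequality $\|\vt'\|_{H^4}^2\le\epsilon\|\nabla^5\vt'\|^2_2+C\epsilon^{-4}\Theta^2$, with $\epsilon=N^{-n_1-n_2}$, bounds $\vt'$ in $H^4\subset C^2$ by a fixed power of $N$. So the right--hand side of \eqref{Pieq} is bounded pointwise by $N^{n}$ for some fixed $n$.

The operator on the left of \eqref{Pieq} is uniformly parabolic with smooth coefficients. Its fundamental solution obeys the classical bounds \cite[Chapters 1 and 9]{Fri}
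\[
|\nabla^k_{x'}G(t,x;t',x')|\le C(t-t')^{-k/2}\mathcal G_{t-t'}(x-x'),\quad k\le2,\qquad\mathcal G_\theta(x)=\theta^{-3/2}e^{-c\operatorname{dist}(x,0)^2/\theta},
\]
uniformly in $a$. We have $\|\mathcal G_\theta\|_1\le C$. Summing \eqref{star} over balls of radii $2^i\sqrt\theta$ gives $\|\mathcal G_\theta\|_*\le C\theta^{-1/2}$. In Duhamel's formula for $\Pi$, the times with $t-t'\le N^{-n-1}$ contribute at most $CN^{-1}$ pointwise. For the other times we move the derivatives onto $G$ and apply the convolution inequality in \eqref{star}. This yields
\[
\sup_t\|\Pi\|_*\le C\|\Pi(0,\cdot)\|_*+\frac CN+C\sup_t\big(\|g_2\|_*+\|\mathbf g_1\|_1+\|g_0\|_1\big)\int_{N^{-n-1}}^T\frac{\mathrm d\theta}\theta\lesssim N^{-1}L .
\]
Hence $L\le2$ and $\|\Pi\|_*\lesssim N^{-1}$.

In particular $\|z-\vt\|_1=o(1)$. The remaining claims follow from the identities
\begin{align*}
\vt'-\vt&=\chi\vt'+(z-\vt),&\vr'\vt'\vu'-\vr\vt\vu&=(\vr'\vt'-\vr\vt)\vu'+\vr\vt(\vu'-\vu),\\
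\vr'\vt'-\vr\vt&=\chi\vr'\vt'+\Pi,&q'\vt'-q\vt&=\chi q'\vt'+(q'-q)z+q(z-\vt).
\end{align*}
Indeed, $|\vu'|\lesssim1$ outside the balls $\{|y|\le2R\}$, these balls contribute $\lesssim VPR^3=N^{-94}$ to the first three differences, and $\|\chi q'\vt'\|_1\lesssim\Theta\nu$ by \eqref{in}.
\end{proof}

\subsubsection{Entropy balance}

Let $l=\log\vt'-\log\vt$. By Lemma \ref{Lcold}, $|s'|\lesssim N^2$. Hence \eqref{close1} and $\vr'\ge c$ give
\begin{equation}\label{ent1}
\vr's'-\vr s=c_v\vr\,l+o(1),\qquad s'\vm'-s\vm=c_v\vm\,l+o(1)\qquad\text{in }C([0,T];L^1).
\end{equation}
Put $\Xi=(\sqrt\kappa\,\nabla\log\vt,\sqrt{D/\vt})$ and define $\Xi'$ accordingly. Integrating \eqref{entr} for $U'$ and for $U$, and using $l(0,\cdot)=0$, we find
\begin{equation}\label{ent2}
c_v\intO{\vr\,l(t,\cdot)}=\int_0^t\intO{\big(|\Xi'|^2-|\Xi|^2\big)}\D t'+o(1).\end{equation}
The positive part $l_+\le|\vt'-\vt|/\vt$ is $o(1)$ in $C([0,T];L^1)$. Therefore $\|\Xi'\|_{L^2L^2}\le\|\Xi\|_{L^2L^2}+o(1)$ and $l$ is bounded in $C([0,T];L^1)$. In particular $\log\vt'$ is bounded in $L^2(0,T;H^1)$.

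Consider any sequence along which $N\to\infty$ and $a$ converges. Then $\vt'\to\vt$ and $\nabla\vu'\to\nabla\vu$ in measure, so $\Xi'\to\Xi$ weakly in $L^2$. By the bound on the norms the convergence is strong. Since $\cA$ is compact, $\|\Xi'-\Xi\|_{L^2L^2}=o(1)$ uniformly in $a$. Returning to \eqref{ent2}, we obtain $l=o(1)$ in $C([0,T];L^1)$. Together with \eqref{close1}, \eqref{ent1} and Lemma \ref{Lpress}, this proves
\begin{equation}\label{dsmall}
d(U',U)=o(1).
\end{equation}

\subsubsection{Momentum and total energy balance}\label{Smom}

Define the error
\[
\mathbb E=\Big(\vr\vu\otimes\vu+\sum b\,\dot X\otimes\dot X-\vr'\vu'\otimes\vu'\Big)-(\vr'\vt'-\vr\vt+\partial_t\Psi)\I+\bS(\nabla(\vu'-\vu)).
\]
Since $\vm'-\vm=\sum(b-\hat b)\dot X-\Div\partial_t\mathbb H+\nabla\Psi$, the identities \eqref{pelmom} and $\partial_t^2\mathbb H=\mathbb Y-\overline{\mathbb Y}$ show that $U'$ solves \eqref{Reyn} with
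\begin{equation}\label{newR}
\Rey'=\Rey-\overline{\mathbb Y}+\Big(\sum\mathbb P+\mathbb M+\mathbb E\Big),
\end{equation}
for any symmetric $\mathbb M$ with $\Div\mathbb M=0$.

We first choose $\mathbb M$. In a ball $\{|y|\le2R\}$,
\[
\vr'\vu'\otimes\vu'-b\,\dot X\otimes\dot X=(\tilde\vr+\omega)\dot X\otimes\dot X+\dot X\otimes\vJ+\vJ\otimes\vu' .
\]
By \eqref{w3} and \eqref{in}, this tensor, as well as $\nabla\vu'$ and $\partial_t\Psi_e=-\dot X\cdot\vj_e$, is $\lesssim V\nu r^{-2}\le P$ in modulus. The pressure there is $\lesssim P$ by Lemma \ref{Lcold}. Outside these balls, the first bracket in $\mathbb E$ and $\nabla(\vu'-\vu)$ are $\lesssim N^{-10}+\omega_1$ by \eqref{amb} and \eqref{out}, while $\vr'\vt'-\vr\vt=\Pi$. Direct differentiation gives $|\partial_t\Psi_\omega|\lesssim\nu+\omega_0+\nu R^{-2}\sum1_{\{|y|\le R\}}$. Altogether,
\begin{equation}\label{Ebound}
|\mathbb E|\le C(\log N)^CP\sum1_{\{|y|\le2R\}}+e,\qquad e=C(\log N)^C\big(N^{-10}+\omega_1+|\Pi|\big),
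\end{equation}
and the same bound holds for the first bracket alone.

The function $e$ is continuous in $(t,x,a)$ and independent of $a$ for $t\le\delta'$. By \eqref{w2} and Lemma \ref{Lpress}, $\|e\|_*<N^{-1/2}$. So for each $(t,a)$ there is a smooth divergence--free tensor that is strictly larger than $e\I$ and whose trace has integral less than $N^{-1/2}$. It remains larger than $e\I$ nearby. Remark \ref{Rpu} combines these tensors into a family $\mathbb M\ge e\I$ with $\Div\mathbb M=0$ and $\intO{\tr\mathbb M}<N^{-1/2}$, independent of $a$ for $t\le\delta'$. Then $(U',\Rey')$ is a $\delta'$--family. By \eqref{conf}, \eqref{Ebound} and $PR^3=o(1)$,
\begin{equation}\label{good}
\sum\mathbb P+\mathbb M+\mathbb E\ge0,\qquad\Big\|\sum\mathbb P+\mathbb M+\mathbb E\Big\|_1+\Big\|\vr'\vu'\otimes\vu'-\vr\vu\otimes\vu-\sum b\,\dot X\otimes\dot X\Big\|_1=o(1).
\end{equation}

It remains to estimate $\overline{\mathbb Y}(t,x)$. At most one pellet contributes at a given $x$, and if it belongs to $Q_j$, then $x\in Q_j$. On $[t-\tau,t+\tau]$ we have $w=(1+o(1))w(t)$, and the argument of $\Gamma$ covers an interval of length at least $c\tau V\ge\ell^{-2}$. For $h\in\{\ell,8\ell\}$, the condition $X\in B_h(x)$ confines $\Gamma$ to an ellipsoid of volume $|B_h|/\det A_j$ with semi--axes at least $\ell$. By Lemma \ref{Lcurve}, it holds during at most the fraction $2C_0|B_h|/\det A_j$ of this time interval. Hence the time average of $\hat{\mathbb P}$ is $O(F\ell^{-2}\ell^3)=o(1)$. Furthermore,
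\[
\hat b\,\dot X\otimes\dot X\le MV^2w^2\psi_\ell(y)A_j^2\le2c_0\|\psi\|_\infty\,\ell^{-3}\det A_j\ 1_{B_\ell(x)}(X)\,w^2\Rey_j .
\]
Its time average is thus at most $C_1c_0w(t)^2\Rey_j$, where $C_1\ge2$ depends only on $C_0$, $\psi$ and $\beta$. We fix $c_0=1/C_1$. In view of \eqref{kin} and \eqref{conf},
\begin{equation}\label{Ybar}
\overline{\mathbb Y}\le w^2\Rey_0+o(1)\I,\qquad\intO{\tr\overline{\mathbb Y}}=2c_0w^2\intO{\tr\Rey_0}+o(1).
\end{equation}

Now \eqref{newR}, \eqref{good} and \eqref{Ybar} give the lower bound for $\Rey'$ in \eqref{Pa}, as well as \eqref{Pb}. The relations \eqref{good} and \eqref{kin} give \eqref{Pc}. They also show that the kinetic energy grows by $c_0w^2\intO{\tr\Rey_0}+o(1)$, which is the amount lost by $\frac12\intO{\tr\Rey}$. The internal energy changes by $o(1)$, so $\cE'=\cE+o(1)$. The other two assertions in \eqref{Pa} are \eqref{dsmall} and \eqref{amb}. This completes the proof of Proposition \ref{P2}, and with it the proofs of Theorems \ref{T1} and \ref{T2}. \qed

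\section{Conclusion}\label{S4}

For the perfect gas in three dimensions, viscosity and heat conduction do not prevent a reservoir of small scale kinetic energy from persisting. On any finite time interval:
\begin{itemize}
\item weak solutions are not unique, even if the total energy is conserved and the balances of internal energy and entropy hold as equalities, see Theorem \ref{T1};
\item the additional entropy production $c_v\vr\tS'$ found in \cite{CFKM} for the Euler system can also be realized with dissipation, for every smooth profile vanishing near $t=0$, and one initial datum serves a compact set of such profiles;
\item bounds on energy, entropy and dissipation do not imply sequential stability, see Theorem \ref{T2} and Remark \ref{Rstab}.
\end{itemize}

The initial data are produced by the construction, and we do not prove existence for arbitrary data. As in \cite{FN}, the total energy balance is imposed only in the integrated form \eqref{N5}. The pellets are large in $L^{3/2}$, so the method does not apply to the equations of state of \cite{FN}, for which the energy controls $\vr$ in $L^{5/3}$. It remains to be seen whether an integrable flux in the local balance of total energy, or a bound on the density in $L^{3/2}$, restores uniqueness.

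\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e, M.~Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.} 196 (2022), 415--455.

\bibitem{BD} D.~Bresch, B.~Desjardins. On the existence of global weak solutions to the Navier--Stokes equations for viscous compressible and heat conducting fluids. \emph{J. Math. Pures Appl.} 87 (2007), 57--90.

\bibitem{BCK} E.~Bru\'e, M.~Colombo, A.~Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. arXiv:2408.07934.

\bibitem{BCV} T.~Buckmaster, M.~Colombo, V.~Vicol. Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1. \emph{J. Eur. Math. Soc.} 24 (2022), 3333--3378.

\bibitem{BV} T.~Buckmaster, V.~Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.} 189 (2019), 101--144.

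\bibitem{CL} A.~Cheskidov, X.~Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.} 229 (2022), 987--1054.

\bibitem{CFKM} E.~Chiodaroli, E.~Feireisl, O.~Kreml, S.~Markfelder. Maximal entropy production principle and the Euler system of gas dynamics. arXiv:2605.26687.

\bibitem{DS} C.~De Lellis, L.~Sz\'ekelyhidi, Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.

\bibitem{Fei} E.~Feireisl. \emph{Dynamics of Viscous Compressible Fluids}. Oxford University Press, 2004.

\bibitem{FN} E.~Feireisl, A.~Novotn\'y. \emph{Singular Limits in Thermodynamics of Viscous Fluids}. Birkh\"auser, 2009.

\bibitem{FN12} E.~Feireisl, A.~Novotn\'y. Weak--strong uniqueness property for the full Navier--Stokes--Fourier system. \emph{Arch. Ration. Mech. Anal.} 204 (2012), 683--706.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, H.~Petzeltov\'a. On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

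\bibitem{Fri} A.~Friedman. \emph{Partial Differential Equations of Parabolic Type}. Prentice-Hall, 1964.

\bibitem{Hoff} D.~Hoff. Discontinuous solutions of the Navier--Stokes equations for multidimensional flows of heat-conducting fluids. \emph{Arch. Ration. Mech. Anal.} 139 (1997), 303--354.

\bibitem{HPZ} G.~Hong, H.~Peng, C.~Zhu. Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$. arXiv:2611.25843.

\bibitem{HWY} T.~Hou, Y.~Wang, C.~Yang. Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation. arXiv:2509.25116.

\bibitem{Hu} X.~Hu. Hausdorff dimension of concentration for isentropic compressible Navier--Stokes equations. arXiv:1606.06825.

\bibitem{HZ} X.~Huang, H.~Zhou. Non-uniqueness from the rest state for the compressible Navier--Stokes equations with classical viscosity. arXiv:2612.10536.

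\bibitem{LQZZ} Y.~Li, P.~Qu, Z.~Zeng, D.~Zhang. Non-uniqueness for the hypo-viscous compressible Navier--Stokes equations. arXiv:2212.05844.

\bibitem{Lions} P.-L.~Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}. Oxford University Press, 1998.

\bibitem{LZ} Y.~Liu, P.~Zhang. Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations. arXiv:2611.27830.

\bibitem{MN} A.~Matsumura, T.~Nishida. The initial value problem for the equations of motion of viscous and heat-conductive gases. \emph{J. Math. Kyoto Univ.} 20 (1980), 67--104.

\bibitem{Serre} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\end{thebibliography}

\end{document}
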